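\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Disjoint cycles in digraphs and oriented graphs:\\
the Bermond--Thomassen conjecture holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1981, Bermond and Thomassen conjectured that every digraph with minimum out-degree at least $2k-1$ contains $k$ vertex-disjoint cycles. In this paper, we prove that minimum out-degree $2k+O(k^{3/4}\sqrt{\ln k})$ is sufficient, whatever the order of the digraph. The leading constant $2$ is best possible, even for oriented graphs of arbitrarily large girth. This establishes the conjecture asymptotically, and improves the bounds $64k$ of Alon and $18k$ of Buci\'c for large $k$. Additionally, we show that every digraph with minimum out-degree $d\geq1$ and nonnegative vertex weights has a cycle carrying at most a $2/d$ fraction of the total weight.
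\end{abstract}

\section{Introduction}

Degree conditions for vertex-disjoint cycles go back to Corr\'adi and Hajnal \cite{CH}, who proved that a graph with at least $3k$ vertices and minimum degree at least $2k$ contains $k$ such cycles. Their theorem is sharp for graphs of every order. When the order is exactly $3k$, it gives a triangle-factor.

The directed analogues of this theorem are less well understood. Our digraphs have no loops or parallel arcs, but they may have cycles of length two. An \emph{oriented graph} is a digraph without such cycles. All cycles are directed, and \emph{disjoint} means vertex-disjoint. We write $\delta^+(D)$ and $\delta^-(D)$ for the minimum out-degree and in-degree of a digraph $D$, and $\delta^0(D)$ for the smaller of the two.

Much is known when the degrees are close to their largest possible value. Keevash and Sudakov \cite{KS} proved that a large oriented graph on $n$ vertices with $\delta^0(D)\geq(1/2-c)n$, for a small constant $c>0$, has disjoint triangles covering all but at most three vertices. Li and Molla \cite{LM} determined when all vertices can be covered. Wang, Yan and Zhang treated the longer cycles.

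\begin{theorem}[Wang et al.\ \cite{WYZ}]\label{WYZ}
For each $\ell\geq4$ there is $c>0$ with the following property. If $n$ is a sufficiently large multiple of $\ell$, then every oriented graph $D$ on $n$ vertices with $\delta^0(D)\geq(1/2-c)n$ contains $n/\ell$ disjoint cycles of length $\ell$.
\end{theorem}

Lo \cite{Lo} later showed that $\delta^0(D)\geq(3/8+\eps)n$ is enough when $\ell$ is large in terms of $\eps$. All these results need degrees that are linear in $n$. For smaller degrees, one can neither cover the digraph nor prescribe the lengths of the cycles. What remains is the question that Corr\'adi and Hajnal answered for graphs: how many disjoint cycles does a given degree force? The following is the central conjecture on this question.

\begin{conjecture}[Bermond and Thomassen \cite{BT}]\label{conj}
Every digraph $D$ with $\delta^+(D)\geq2k-1$ contains $k$ disjoint cycles.
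\end{conjecture}

Let $f(k)$ be the least integer such that $\delta^+(D)\geq f(k)$ forces $k$ disjoint cycles. The complete digraph on $2k-1$ vertices shows that $f(k)\geq2k-1$. Conjecture~\ref{conj} was proved for $k=2$ by Thomassen \cite{Th}, and for $k=3$ by Lichiardopol, P\'or and Sereni \cite{LPS}. It also holds for tournaments \cite{BBT} and for bipartite tournaments \cite{BLL}. A relaxation of the conjecture and a variant with distinct cycle lengths were studied recently in \cite{BMSSW} and \cite{AS}, respectively.

For general digraphs, Thomassen \cite{Th} proved that $f(k)\leq(k+1)!$. Alon \cite{Alon} obtained the first linear bound, $f(k)\leq64k$. To our knowledge, the best bound so far is the following.

\begin{theorem}[Buci\'c \cite{Bu}]\label{Bucic}
Every digraph $D$ with $\delta^+(D)\geq18k$ contains $k$ disjoint cycles.
\end{theorem}

Our main result gives the conjectured number of cycles up to a term of lower order.

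\begin{theorem}\label{main}
Let $d$ be a positive integer. Every digraph $D$ with $\delta^+(D)\geq d$ contains at least
\[
\frac d2-30\,d^{3/4}\sqrt{\ln d}
\]
disjoint cycles.
\end{theorem}

The constant $1/2$ cannot be increased, even if short cycles are forbidden. For $g\geq3$, define $f_g(k)$ in the same way as $f(k)$, but considering only oriented graphs with no cycle of length less than $g$.

\begin{corollary}\label{threshold}
For all sufficiently large $k$ and all $g\geq3$,
\[
2k-1\leq f_g(k)\leq f(k)\leq\big\lceil 2k+200\,k^{3/4}\sqrt{\ln k}\,\big\rceil .
\]
In particular, the minimum out-degree threshold for $k$ disjoint cycles is $(2+o(1))k$, both for digraphs and for oriented graphs.
\end{corollary}

Alon, McDiarmid and Molloy \cite{AMM} conjectured that every $d$-regular digraph has $\binom{d+1}2$ arc-disjoint cycles. Alon \cite{Alon} observed that a linear bound on $f(k)$ gives a quadratic number of such cycles. Applied to Theorem~\ref{Bucic}, his argument gives about $d^2/36$. Applied to Theorem~\ref{main}, it comes asymptotically within a factor of two of the conjectured number.

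\begin{corollary}\label{arcs}
Every digraph $D$ with $\delta^+(D)\geq d\geq1$ contains at least $d^2/4-30\,d^{7/4}\sqrt{\ln d}$ arc-disjoint cycles.
\end{corollary}

The factor $2$ in our results comes from the following weighted theorem. For a function $w$ on the vertices, $w(X)$ denotes the sum of $w$ over a vertex set $X$.

\begin{theorem}\label{light}
Let $D$ be a digraph with $\delta^+(D)\geq1$, and let $w\colon V(D)\to[0,\infty)$. Then $D$ has a cycle $C$ with
\[
w(V(C))\leq\frac{2\,w(V(D))}{\delta^+(D)}.
\]
\end{theorem}

By linear programming duality, Theorem~\ref{light} says that $D$ has a fractional packing of cycles of value at least $\delta^+(D)/2$. For constant weights, it is slightly weaker than the theorem of Chv\'atal and Szemer\'edi \cite{CS} that an $n$-vertex digraph with minimum out-degree $d$ has a cycle of length at most $2n/(d+1)$. We need arbitrary weights in order to obtain disjoint cycles. This is done in the next theorem, whose error term still depends on the order of the digraph.

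\begin{theorem}\label{order}
Let $d$ be a positive integer. Every digraph $D$ on $n$ vertices with $\delta^+(D)\geq d$ contains at least $d/2-17\,d^{3/4}\sqrt{\ln(2n)}$ disjoint cycles.
\end{theorem}

In Section~2, we deduce Theorem~\ref{main} and its corollaries from Theorem~\ref{order}. Section~3 prepares the proof of Theorem~\ref{order}: Subsection~3.1 fixes the notation, Subsection~3.2 outlines the argument, and Subsection~3.3 contains the tools, including the proof of Theorem~\ref{light}. Theorem~\ref{order} is proved in Section~4.

\section{Proof of Theorem \ref{main}}

To apply Theorem~\ref{order}, we show that a smallest counterexample to Theorem~\ref{main} has order polynomial in $d$. This reduction is not new. The contraction in Lemma~\ref{reduce} is due to Thomassen \cite{Th}, and its use to bound the order is due to Alon \cite{Alon}. We include a proof that allows cycles of length two.

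Let $\nu(D)$ be the maximum number of disjoint cycles in $D$. For a vertex $v$, let $N^+(v)$ and $N^-(v)$ be its sets of out-neighbours and in-neighbours, and put $N^{\pm}[v]=N^{\pm}(v)\cup\{v\}$. We use Tur\'an's theorem in the following form: a graph with $n$ vertices and average degree at most $t$ has an independent set of size at least $n/(t+1)$.

\begin{lemma}\label{reduce}
Let $d$ be a positive integer and let $D_0$ be a digraph with $\delta^+(D_0)\geq d$. Then there is a digraph $D$ such that
\[
\delta^+(D)\geq d,\qquad \nu(D)\leq\nu(D_0),\qquad |V(D)|\leq(d^2+d+1)\,\nu(D).
\]
\end{lemma}

\begin{proof}
Among all digraphs $D$ with $\delta^+(D)\geq d$ and $\nu(D)\leq\nu(D_0)$, choose one with the fewest vertices and, subject to this, the fewest arcs. Every out-degree of $D$ equals $d$, since otherwise we could delete an arc. Every vertex has an in-neighbour, since otherwise we could delete that vertex.

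We first show that $N^-[v]$ contains the vertex set of a cycle for every vertex $v$. This is clear if $v$ lies on a cycle of length two, so assume that it does not. Suppose that some $u\in N^-(v)$ has no in-neighbour in $N^-(v)$. Form $D'$ by deleting $u$ and adding the arc $zv$ for each $z\in N^-(u)$. No loop is created, because $v\notin N^-(u)$. None of the added arcs was already present, because $N^-(u)\cap N^-(v)=\emptyset$. Hence every out-degree of $D'$ equals $d$.

A family of disjoint cycles in $D'$ uses at most one added arc, as all these arcs end at $v$. Replacing such an arc $zv$ by the path $zuv$ gives a family of disjoint cycles in $D$. Thus $\nu(D')\leq\nu(D)$, contrary to the choice of $D$. It follows that every vertex of the nonempty set $N^-(v)$ has an in-neighbour in this set. So $N^-(v)$ contains the vertex set of a cycle, as required.

Now let $n=|V(D)|$. Let $G$ be the graph on $V(D)$ in which two distinct vertices $v,v'$ are adjacent when $N^-[v]\cap N^-[v']\neq\emptyset$. This happens exactly when $v,v'\in N^+[z]$ for some vertex $z$. Therefore $G$ has at most $n\binom{d+1}2$ edges, and it has an independent set $I$ with $|I|\geq n/(d^2+d+1)$. The sets $N^-[v]$ with $v\in I$ are disjoint and each contains a cycle. Hence $\nu(D)\geq n/(d^2+d+1)$.
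\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
Suppose that some digraph $D_0$ satisfies $\delta^+(D_0)\geq d$ and
\begin{equation}\label{counter}
\nu(D_0)<d/2-30\,d^{3/4}\sqrt{\ln d}.
\end{equation}
Since $D_0$ has a cycle, the right-hand side exceeds $1$. This forces $d\geq3$ and then $d^{1/4}>60$. In particular, $d>10$.

Let $D$ be given by Lemma~\ref{reduce}, and let $n$ be its order. As $\nu(D)<d/2$ and $d>10$, we have
\[
2n<d(d^2+d+1)\leq d^{3.1}.
\]
Theorem~\ref{order} and the inequality $17\sqrt{3.1}<30$ now give
\[
\nu(D_0)\geq\nu(D)\geq d/2-17\,d^{3/4}\sqrt{3.1\ln d}\geq d/2-30\,d^{3/4}\sqrt{\ln d},
\]
which contradicts (\ref{counter}).\hfill$\Box$

\medskip
\noindent\textbf{Proof of Corollary \ref{threshold}.}
Let $d=\lceil2k+200k^{3/4}\sqrt{\ln k}\,\rceil$. For large $k$ we have $d\leq3k$ and $\ln d\leq2\ln k$, so
\[
30\,d^{3/4}\sqrt{\ln d}\leq30\cdot3^{3/4}\sqrt2\;k^{3/4}\sqrt{\ln k}<100\,k^{3/4}\sqrt{\ln k}.
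\]
Theorem~\ref{main} gives $f(k)\leq d$, and clearly $f_g(k)\leq f(k)$.

For the lower bound, we lengthen the cycles of a complete digraph; see \cite{BM} for related examples. Take a set $S$ of $2k-1$ vertices. For each $s\in S$, add new disjoint sets $W_{s,1},\ldots,W_{s,g}$, each of size $2k-2$. Include all arcs from $s$ to $W_{s,1}$, from $W_{s,i}$ to $W_{s,i+1}$ for $1\leq i<g$, and from $W_{s,g}$ to $S\setminus\{s\}$. Every vertex has out-degree $2k-2$.

Every cycle meets $S$. After visiting $s\in S$, it passes through $W_{s,1},\ldots,W_{s,g}$ and then visits a different vertex of $S$. So every cycle has length greater than $g$ and contains at least two vertices of $S$. Thus we have an oriented graph with no cycle shorter than $g$ and at most $k-1$ disjoint cycles.\hfill$\Box$

\medskip
\noindent\textbf{Proof of Corollary \ref{arcs}.}
Deleting the arcs of a family of disjoint cycles lowers each out-degree by at most one. We may therefore apply Theorem~\ref{main} with $j=d,d-1,\ldots,1$ in place of $d$, each time deleting the arcs of the cycles found. The total number of cycles is at least
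\[
\sum_{j=1}^d\Big(\frac j2-30\,j^{3/4}\sqrt{\ln j}\Big)\geq\frac{d^2}4-30\,d^{7/4}\sqrt{\ln d}.\eqno\Box
\]

\smallskip
\emph{Remark.} We do not prove the exact bound $2k-1$ of Conjecture~\ref{conj}, and our bound improves Theorem~\ref{Bucic} only for large $k$. It would also be interesting to know whether every oriented graph with $\delta^0(D)\geq d$ has $(2/3-o(1))d$ disjoint cycles. Regular tournaments show that this would be best possible.

\section{Preparation for Theorem \ref{order}}

\subsection{Terminology and notation}

All digraphs are finite and have at least one vertex. Let $H$ be a digraph. For $v\in V(H)$, we write $N_H^+(v)$ and $N_H^-(v)$ for its out-neighbourhood and in-neighbourhood in $H$, and we put $d_H^+(v)=|N_H^+(v)|$. For $X\subseteq V(H)$, we put $d_H^+(v,X)=|N_H^+(v)\cap X|$. The subdigraph induced by $X$ is $H[X]$, and $H-X=H[V(H)\setminus X]$.

A \emph{walk} from $x$ to $y$ is a sequence $v_0v_1\cdots v_t$ with $t\geq1$, $v_0=x$ and $v_t=y$, in which each $v_{i-1}v_i$ is an arc. Note that a walk has at least one arc. It is \emph{closed} if $x=y$. Given nonnegative vertex weights $w$, the \emph{cost} of the walk is $w(v_1)+\cdots+w(v_t)$, so its initial term $v_0$ is not counted. Costs add when walks are concatenated. The cost of a closed walk is at least the weight of some cycle contained in it.

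\subsection{Proof overview of Theorem \ref{order}}

We delete cycles one at a time, and we want each deletion to lower the minimum out-degree by about two. This cannot be arranged at every step, since a single vertex may have many out-neighbours on the deleted cycle. We therefore follow the potential
\[
\Phi(H)=\sum_{v\in V(H)}d_H^+(v)^{-q},
\]
where $H$ is the remaining digraph and $q$ is large. The number $\Phi(H)^{-1/q}$ is a smoothed version of $\delta^+(H)$. Greedy choices guided by such potentials are standard; see Raghavan \cite{Ra}.

To first order, the increase of $\Phi$ caused by deleting a cycle is a sum of vertex weights over that cycle. Theorem~\ref{light} supplies a cycle for which this sum corresponds to a loss of two. However, the first-order estimate is accurate only if the cycle contains a very small proportion of every out-neighbourhood. We ensure this by applying Theorem~\ref{light} inside a sparse random vertex set. Sampling reduces the total weight and the minimum out-degree by almost the same factor, so the bound on the weight of the cycle is almost unchanged.

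To prove Theorem~\ref{light}, we use the weights as lengths and grow a ball around a vertex. This is the region-growing method of Leighton and Rao \cite{LR}, which Seymour \cite{Se} used for fractional packings of directed cycles. If a ball has a small boundary, then it has large minimum out-degree, so it is heavy by induction. On the other hand, when the centre is chosen with probability proportional to its weight and the radius is uniform, the ball contains on average at most half of the total weight. Comparing these two facts gives the factor $2$.

\subsection{Tools for finding a light cycle}

The following lemma is the key to the paper.

\begin{lemma}\label{key}
Let $D$ be a digraph and let $w\colon V(D)\to[0,\infty)$ satisfy $w(V(C))\geq1$ for every cycle $C$ of $D$. Then $2\,w(V(D))\geq\delta^+(D)$.
\end{lemma}

\begin{proof}
Put $V=V(D)$, $W=w(V)$ and $d=\delta^+(D)$. We use induction on $|V|$. There is nothing to prove when $d=0$, which includes the case $|V|=1$. So let $d\geq1$. Then $D$ has a cycle, and hence $W>0$.

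For $x,y\in V$, let $\rho(x,y)$ be the least cost of a walk from $x$ to $y$ if there is such a walk of cost less than $1$. Otherwise, let $\rho(x,y)=1$. Every closed walk has cost at least $1$. Therefore
\begin{equation}\label{sym}
\rho(x,x)=1\quad\text{and}\quad\rho(x,y)+\rho(y,x)\geq1\qquad\text{for all }x,y\in V.
\end{equation}

Fix $x\in V$. For $0\leq r<1$, define
\begin{align*}
B_r&=\{y\in V:\ \rho(x,y)\leq r\},\\
S_r&=\{y\in V\setminus B_r:\ y\text{ has an in-neighbour in }B_r\cup\{x\}\}.
\end{align*}
By (\ref{sym}), $x\notin B_r$, so $B_r$ is a proper subset of $V$. We claim that
\begin{equation}\label{ball}
2\,w(B_r)+|S_r|\geq d.
\end{equation}
If $B_r=\emptyset$, then $S_r=N_D^+(x)$ and (\ref{ball}) holds. Otherwise, every out-neighbour of a vertex of $B_r$ lies in $B_r\cup S_r$, so $\delta^+(D[B_r])\geq d-|S_r|$. The induction hypothesis, applied to $D[B_r]$ with the same weights, then gives (\ref{ball}).

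Next we integrate (\ref{ball}) over $r\in[0,1)$. A vertex $y$ belongs to $B_r$ exactly when $r\geq\rho(x,y)$. Hence
\begin{equation}\label{intB}
\int_0^1w(B_r)\,dr=\sum_{y\in V}w(y)\big(1-\rho(x,y)\big).
\end{equation}
If $y\in S_r$, then either $xy$ is an arc, or a walk from $x$ of cost at most $r$ can be extended to $y$ by one arc. In both cases $r<\rho(x,y)\leq r+w(y)$. Thus the values of $r$ for which $y\in S_r$ lie in an interval of length $w(y)$, and so
\begin{equation}\label{intS}
\int_0^1|S_r|\,dr\leq W.
\end{equation}
Combining (\ref{ball})--(\ref{intS}), we obtain
\begin{equation}\label{each}
d\leq W+2\sum_{y\in V}w(y)\big(1-\rho(x,y)\big)\qquad\text{for every }x\in V.
\end{equation}

Finally, multiply (\ref{each}) by $w(x)$ and sum over $x$. Symmetrizing the double sum and using (\ref{sym}), we get
\[
dW\leq W^2+\sum_{x,y\in V}w(x)w(y)\big(2-\rho(x,y)-\rho(y,x)\big)\leq2W^2.
\]
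Since $W>0$, this yields $d\leq2W$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{light}.}
As $\delta^+(D)\geq1$, the digraph $D$ has a cycle. Let $m$ be the least weight of a cycle. If $m=0$, we are done. Otherwise, Lemma~\ref{key} applied to $w/m$ gives $2\,w(V(D))/m\geq\delta^+(D)$, as required.\hfill$\Box$

\medskip
For the sampling step, we use the Chernoff bound.

\begin{lemma}[Janson et al.\ \cite{JLR}, Corollary 2.3]\label{chernoff}
If $X$ is a binomial random variable and $0<a\leq3/2$, then
$\mathbb P\big(|X-\mathbb EX|\geq a\,\mathbb EX\big)\leq2\exp(-a^2\,\mathbb EX/3)$.
\end{lemma}

\section{The proof of Theorem \ref{order}}

Let $D$ be a digraph on $n$ vertices with $\delta^+(D)\geq d\geq1$. Set
\[
L=\ln(2n),\qquad\eps=\frac{\sqrt L}{d^{1/4}},\qquad q=\frac L\eps,\qquad p=\frac1{4\sqrt d}.
\]
We must show that $\nu(D)\geq d/2-17\eps d$, so we may assume that $\eps<1/34$. Since $n\geq2$, we have $L>1$ and $q>1$. The parameters satisfy
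\begin{equation}\label{param}
\eps^2d=L\sqrt d,\qquad4pq=\eps,\qquad p\leq1/4.
\end{equation}
They remain fixed throughout this section.

\begin{definition}
Let $s>0$ be a real number. An induced subdigraph $H$ of $D$ is \emph{$s$-good} if $\delta^+(H)\geq1$ and
\[
\Phi(H):=\sum_{v\in V(H)}d_H^+(v)^{-q}\leq s^{-q}.
\]
\end{definition}

Each term of this sum is at most $s^{-q}$. Hence an $s$-good subdigraph $H$ has $\delta^+(H)\geq s$.

\subsection{Properties of good subdigraphs}

The first claim gives the starting point of the deletion process, and the second describes one step.

\begin{claim}\label{start}
$D$ is $(1-\eps)d$-good.
\end{claim}

\begin{proof}
Since $n\leq e^L=e^{q\eps}$ and $e^{-\eps}\geq1-\eps$, we have
\[
\Phi(D)\leq n\,d^{-q}\leq(d\,e^{-\eps})^{-q}\leq\big((1-\eps)d\big)^{-q}.\qedhere
\]
\end{proof}

\begin{claim}\label{step}
Let $(32\eps)^2d<s\leq d$, and put $a=4\eps\sqrt{d/s}$ and $s'=s-2-8a$. Then $s'>0$, and every $s$-good subdigraph $H$ has a cycle $C$ such that $H-V(C)$ is $s'$-good.
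\end{claim}

\begin{proof}
The bounds on $s$ give $4\eps\leq a<1/8$. By (\ref{param}) they also give $s>1024L\sqrt d>1024$, so $s'>0$.

\medskip
\noindent\textbf{Step 1.} Choose a sparse set that meets every out-neighbourhood in the expected proportion.

\smallskip
Put each vertex of $H$ into a set $U$ independently with probability $p$. For $v\in V(H)$, the variable $d_H^+(v,U)$ is binomial with mean $p\,d_H^+(v)\geq ps$. By (\ref{param}),
\[
a^2ps=16\eps^2d\,p=4L.
\]
By Lemma~\ref{chernoff}, the probability that one of these variables differs from its mean by at least $a$ times that mean is at most $2ne^{-4L/3}<1$. So we can fix $U\subseteq V(H)$ such that
\begin{equation}\label{sample}
(1-a)\,p\,d_H^+(v)\leq d_H^+(v,U)\leq(1+a)\,p\,d_H^+(v)\qquad\text{for every }v\in V(H).
\end{equation}
In particular, $U$ is nonempty and
\begin{equation}\label{degU}
\delta^+(H[U])\geq(1-a)ps>0.
\end{equation}

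\medskip
\noindent\textbf{Step 2.} Find a light cycle in $H[U]$.

\smallskip
For $u\in V(H)$, define
\[
w(u)=\sum_{v\in N_H^-(u)}d_H^+(v)^{-q-1}.
\]
Changing the order of summation, we see that every $X\subseteq V(H)$ satisfies
\begin{equation}\label{wX}
w(X)=\sum_{v\in V(H)}\frac{d_H^+(v,X)}{d_H^+(v)}\;d_H^+(v)^{-q}.
\end{equation}
It follows from (\ref{sample}) that $w(U)\leq(1+a)p\,\Phi(H)\leq(1+a)p\,s^{-q}$. By (\ref{degU}) and Theorem~\ref{light}, the digraph $H[U]$ has a cycle $C$ with
\begin{equation}\label{wC}
w(V(C))\leq\frac{2\,w(U)}{(1-a)ps}\leq\frac{2(1+a)}{1-a}\,s^{-q-1}.
\end{equation}

\medskip
\noindent\textbf{Step 3.} Estimate the potential of $H'=H-V(C)$.

\smallskip
For $v\in V(H)$, let $x_v=d_H^+(v,V(C))/d_H^+(v)$. Since $V(C)\subseteq U$, (\ref{sample}) gives $x_v\leq2p<1$. Hence every vertex of $H$ has an out-neighbour outside $V(C)$. Thus $H'$ has at least one vertex, $\delta^+(H')\geq1$, and
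\[
d_{H'}^+(v)=(1-x_v)\,d_H^+(v)\qquad\text{for every }v\in V(H').
\]
Bernoulli's inequality, $q>1$ and (\ref{param}) yield
\[
(1-x_v)^{q+1}\geq1-(q+1)x_v\geq1-4pq=1-\eps.
\]
So, by the mean value theorem,
\[
(1-x_v)^{-q}\leq1+q\,x_v(1-x_v)^{-q-1}\leq1+\frac{q\,x_v}{1-\eps}.
\]
Multiply by $d_H^+(v)^{-q}$ and sum over $v\in V(H)$. The vertices of $C$ only add nonnegative terms. Using (\ref{wX}) with $X=V(C)$ and then (\ref{wC}), we obtain
\[
\Phi(H')\leq\Phi(H)+\frac q{1-\eps}\,w(V(C))\leq s^{-q}\Big(1+\frac{q\theta}s\Big),
\quad\text{where }\theta=\frac{2(1+a)}{(1-a)(1-\eps)}.
\]
As $\eps\leq a/4$ and $a<1/8$, we have
\[
(1+4a)(1-a)(1-\eps)\geq(1+4a)(1-5a/4)=1+11a/4-5a^2\geq1+a.
\]
Therefore $\theta\leq2+8a$, and $s\,e^{-\theta/s}\geq s-\theta\geq s'>0$. It follows that
\[
\Phi(H')\leq s^{-q}e^{q\theta/s}=\big(s\,e^{-\theta/s}\big)^{-q}\leq(s')^{-q}.
\]
Hence $H'$ is $s'$-good.
\end{proof}

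\subsection{Completion of Theorem \ref{order}}

It remains to count how often Claim~\ref{step} can be applied. For $0<s\leq d$, put
\[
h(s)=\frac s2-16\eps\sqrt{ds}.
\]

\begin{claim}\label{count}
If $0<s\leq d$ and $H$ is $s$-good, then $\nu(H)\geq h(s)$.
\end{claim}

\begin{proof}
We use induction on $|V(H)|$. If $s\leq(32\eps)^2d$, then $h(s)\leq0$ and there is nothing to prove. Otherwise, let $a$, $s'$ and $C$ be as in Claim~\ref{step}. The subdigraph $H-V(C)$ is $s'$-good and has fewer vertices than $H$, so
\[
\nu(H)\geq1+\nu(H-V(C))\geq1+h(s').
\]
Since $s-s'=2+8a\geq2$, we have
\[
\sqrt s-\sqrt{s'}=\frac{s-s'}{\sqrt s+\sqrt{s'}}\geq\frac1{\sqrt s}.
\]
Recalling that $a=4\eps\sqrt{d/s}$, we get
\[
h(s)-h(s')=1+4a-16\eps\sqrt d\,\big(\sqrt s-\sqrt{s'}\big)\leq1+4a-16\eps\sqrt{d/s}=1.
\]
Thus $\nu(H)\geq h(s)$.
\end{proof}

By Claims~\ref{start} and~\ref{count},
\[
\nu(D)\geq h\big((1-\eps)d\big)\geq\frac{(1-\eps)d}2-16\eps d\geq\frac d2-17\eps d
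=\frac d2-17\,d^{3/4}\sqrt{\ln(2n)}.
\]
This proves Theorem~\ref{order}, and with it Theorem~\ref{main}.\hfill$\Box$

\end{document}
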